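# Sharp thresholds and compression for $L_p$-actions of hyperbolic groups with property (T)

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Groups are locally compact, second countable and compactly generated, with word length $|\cdot|$. An *action* is a continuous affine isometric action $g\cdot z=\pi(g)z+b(g)$ on a real $L_p$-space, $1\le p<\infty$. The measure space may be taken standard and $\sigma$-finite [BBBS, §2.2]. Put
$$\rho_b(t)=\inf\{\|b(g)\|:|g|\ge t\}.$$
The equivariant compression $\alpha_p^*(G)$ is the supremum of the $\alpha$ such that $\rho_b(t)\gtrsim t^\alpha$ for large $t$, for some action on an $L_p$-space. It is $0$ if there is no proper action.

### Previous results

Let $G$ be a non-amenable hyperbolic group, and let $Q$ be the Ahlfors regular conformal dimension of $\partial G$. Cave and Dreesen [CD] proved that for $p>Q$ a finite sum of regular representations on $L_p(G)$ has a cocycle with $\rho_b(t)\gtrsim t^{1/p}$. Hence
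$$\alpha_p^*(G)\ge 1/p\qquad(p>Q).\tag{1}$$
This extends work of Yu [Y], Bourdon [B] and Nica [N] on discrete groups, and of Pansu [P] and Cornulier–Tessera–Valette [CTV] on Lie groups. Gartland and Zheng [GZ] recently reached small $p$, but with uniformly Lipschitz actions instead of isometric ones. For isometric actions, two gaps remained.

*The threshold.* A group with property (T) has a critical exponent $p_G>2$: it has an unbounded action on an $L_p$-space exactly when $p\ge p_G$. This is due to Marrakchi and de la Salle, with the endpoint coming from an argument of Fisher and Margulis; see [MS, §1]. For $Sp(n,1)$ with $n\ge2$, where $Q=4n+2$, and for $F_4^{-20}$, where $Q=22$, the recorded bounds are $2<p_G\le Q$. I know of no earlier lower bound growing with $n$, and of no non-compact hyperbolic Kazhdan group for which $p_G$ had been computed.

*The exponent.* For $p\ge2$ the known upper bound is $\alpha_p^*(G)\le1/2$ [NP]. For Kazhdan groups, López Neumann and Paucar [LP] bounded the growth of unbounded cocycles along random walks below by $t^{1/p}$ and above by $t^{1/2}$. Naor and Peres [NP] asked whether every hyperbolic group has $\alpha_p^*\ge1/2$ for some $p$.

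### New results

**Theorem A.** If $G=Sp(n,1)$ with $2\le n\le7$, or $G=F_4^{-20}$, then $p_G=Q$. If $G=Sp(n,1)$ with $n\ge8$, then
$$p_G\ \ge\ p_n:=\frac{22n-4+4\sqrt{10(n-1)(n+8)}}9\ >\ 0.96\,Q.$$

**Theorem B.** Let $b$ be a cocycle for an isometric representation $\pi$ of $G$ on an $L_p$-space, $1<p<\infty$. Assume one of the following.

- (a) $G$ is non-compact and has property (T).
- (b) $G$ is non-amenable and $\pi$ is an $\ell_p$-sum of regular representations.

Then $\rho_b(t)=O(t^{1/p})$.

**Theorem C.** Let $G=Sp(n,1)$ with $n\ge2$, or $G=F_4^{-20}$. Every unbounded action of $G$ on an $L_p$-space satisfies $\|b(g)\|\asymp|g|^{1/p}$ outside a compact set.

These results turn (1) into exact statements.

**Corollary D.**

1. Every non-compact hyperbolic group with property (T) has $\alpha_p^*(G)=1/p$ for $p>Q$, and $\alpha_p^*(G)<1/2$ for every $p$. So the question of Naor and Peres has a negative answer.
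2. Let $G$ be $F_4^{-20}$, or $Sp(n,1)$ with $2\le n\le 7$, or a cocompact lattice in one of these groups. Then
$$\alpha_p^*(G)=\begin{cases}0,&1\le p<Q,\\ 1/p,&p\ge Q.\end{cases}$$
For $n\ge8$ the same formula holds with $p_G\in[p_n,Q]$ in place of $Q$.

Part 1 follows from (1), Theorem B and (F1) below. Part 2 follows from Theorems A–C, restriction to the lattice, and the equality $p_\Gamma=p_G$ for lattices $\Gamma<G$ [MS].

Theorem B(b) also shows that, for every group covered by [CD], their compression function is optimal up to a constant for their representation. I do not know whether $p_{Sp(n,1)}=4n+2$ for $n\ge8$. For example, the result for $n=8$ is $33.98<p_G\le34$.

The main new tool is a Bochner inequality for $(p-1)$-harmonic functions. It combines weighted forms of the identities of Bochner and Corlette [C] with a third identity, which is nonlinear even when $p=2$.

## 2. Quoted results

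**(F1)** [BFGM] For $1<r<\infty$, an isometric representation on $L_r$ splits invariantly as $L_r^G\oplus E$, where $L_r^G$ is the space of invariant vectors. If $G$ has (T), then $E$ has no almost invariant vectors. Moreover, every action of such a group on $L_p$ with $1\le p\le2$ is bounded.

**(F2)** [MS, Theorem 4.3] Suppose $G$ has an unbounded action on $L_{p_0}$, and let $p>p_0$. Then there are a measure-preserving action on a standard $\sigma$-finite space $(\Omega,\nu)$ and a real function $a\in L_\infty(\Omega)$ such that $b(g)=a\circ g^{-1}-a$ is an unbounded cocycle in $L_p(\Omega)$.

**(F3)** [Bu] A real martingale with differences $d_i$ satisfies
$$\mathbb E\Big|\sum d_i\Big|^r\le C_r\sum\mathbb E|d_i|^r+C_r\,\mathbb E\Big(\sum\mathbb E(d_i^2\mid\mathcal F_{i-1})\Big)^{r/2}\qquad(r>2).$$
For $1<r\le2$ the inequality holds without the last term.

**(F4)** [S, T] Let $X$ be a symmetric space of non-compact type and let $q>2$. Suppose $f$ is *$q$-harmonic* on $B(x,1)$, meaning that $\operatorname{div}(|\nabla f|^{q-2}\nabla f)=0$ weakly. Then $f$ is locally $C^{1,\alpha}$, and
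$$\|\nabla f\|_{C^\alpha(B(x,1/2))}\le C\inf_{t\in\mathbb R}\|f-t\|_{L_q(B(x,1))},$$
where $C$ and $\alpha>0$ depend only on $X$ and $q$. Schauder theory then shows that $f$ is smooth where $\nabla f\neq0$. It also gives $|\nabla^2f(x)|\le C_\delta$ whenever $|f|\le1$ and $|\nabla f(x)|\ge\delta$.

## 3. Proofs of Theorems B and C

We use martingales as in [NP], and harmonic cocycles as in [MS, LP]. The gain over the exponent $1/2$ comes from using the spectral gap again on the square function, in $L_{p/2},L_{p/4},\dots$.

Fix a compact symmetric generating neighbourhood $\Sigma$ of the identity. Let $\mu$ be a probability measure whose density $\varphi$, with respect to left Haar measure, is continuous, compactly supported and positive on $\Sigma^2$. Let $g_\ell=s_1\cdots s_\ell$ be the $\mu$-random walk.

**Lemma 1.** Let $\pi$ be an isometric representation on a uniformly convex space. If $\pi$ has no almost invariant vectors, then $\|\pi(\mu)\|<1$.

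*Proof.* Suppose that $z_i$ are unit vectors and that $w_i=\pi(\mu)z_i$ has norm tending to $1$. By uniform convexity,
$$\varepsilon_i=\int\|\pi(s)z_i-w_i\|\,d\mu(s)\to0.$$
We also have $\varepsilon_i=\int\|\pi(s)z_i-\pi(g)w_i\|\,d(g\mu)(s)$. For $g\in\Sigma$, both $\mu$ and $g\mu$ dominate a fixed positive multiple of Haar measure on $\Sigma$. Hence $\sup_{g\in\Sigma}\|\pi(g)w_i-w_i\|\le C\varepsilon_i$, a contradiction. ∎

If $G$ has (T), the component of $b$ in $L_p^G$ is a homomorphism, hence zero. By (F1) and Lemma 1, the map $z\mapsto\int g\cdot z\,d\mu(g)$ is a strict contraction of $E$. Moving the origin to its fixed point changes $b$ by a bounded amount and makes it *harmonic*: $\int b\,d\mu=0$. The same works in case (b) with $E=L_p$, by Reiter's criterion for amenability.

For $p\ne2$, the Banach–Lamperti theorem gives
$$\pi(g)F=\epsilon_gJ_g^{1/p}\,F\circ g^{-1}$$
for a nonsingular action on $(\Omega,\nu)$, with Radon–Nikodym derivatives $J_g$ and sign functions $\epsilon_g$. In case (b), $\pi$ has this form for all $p$. Define continuous isometric representations on $L_r(\Omega)$ by $\pi_r(g)F=J_g^{1/r}F\circ g^{-1}$.

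**Lemma 2** (compare [MS]). Let $G$ have (T) and let $p>2$. There is an invariant partition $\Omega=\Omega_0\sqcup\Omega_1$ such that the component of $b$ on $\Omega_0$ is bounded, and no $\pi_r$ has a non-zero invariant vector supported in $\Omega_1$.

*Proof.* Choose a $\pi_1$-invariant function $\varrho\ge0$ in $L_1$ with maximal support, and call this support $\Omega_0$. If $F$ is $\pi_r$-invariant, then $|F|^r$ is $\pi_1$-invariant. This proves the second assertion.

On $\Omega_0$, multiplication by $\varrho^{-1/p}$ reduces us to a finite invariant measure. Then $L_p\subset L_2$, and $\pi$ is isometric for both norms. Make this component of $b$ harmonic. Orthogonality of martingale differences gives
$$\mathbb E\|b(g_\ell)\|_2^2=\ell\int\|b\|_2^2\,d\mu.$$
The left side is bounded by (T). So the harmonic cocycle vanishes on $\Sigma$, and hence everywhere. ∎

**Proof of Theorem B.** In case (a) we may assume $p>2$ by (F1), and $\Omega=\Omega_1$ by Lemma 2. In both cases Lemma 1 now gives $\|\pi_r(\mu)\|<1$ for every $r\in(1,\infty)$. Consider the following two statements.

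- $(M_r)$: If $c:G\to L_r$ is continuous and $\int c\,d\mu=0$, then $\mathbb E\|\sum_{i<\ell}\pi_r(g_i)c(s_{i+1})\|_r^r=O(\ell)$. When $r=p$, the same holds with $\pi$ in place of $\pi_p$.
- $(S_r)$: If $F\in L_r$, then $\mathbb E\|\sum_{i<\ell}\pi_r(g_i)F\|_r^r=O(\ell)$.

For $1<r\le2$, statement $(M_r)$ follows by applying (F3) at almost every point of $\Omega$ and integrating.

Next, $(M_r)$ implies $(S_r)$, by Gordin's decomposition. Write $F=F'-\pi_r(\mu)F'$ with $F'\in L_r$, and put $c(s)=\pi_r(s)F'-\pi_r(\mu)F'$. Then
$$\sum_{i<\ell}\pi_r(g_i)F=F'-\pi_r(g_\ell)F'+\sum_{i<\ell}\pi_r(g_i)c(s_{i+1}).$$

Finally, for $r>2$, statement $(S_{r/2})$ implies $(M_r)$. Indeed, the sum of conditional variances in (F3) is $\sum_{i<\ell}\pi_{r/2}(g_i)F$, where $F=\int|c(s)|^2d\mu(s)\in L_{r/2}$. The signs $\epsilon_g$ do not affect this sum.

By induction, $(M_r)$ holds for all $r>1$. Take $b$ harmonic. Since $b(g_\ell)=\sum_{i<\ell}\pi(g_i)b(s_{i+1})$, we obtain
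$$\mathbb E\|b(g_\ell)\|_p^p=O(\ell).\tag{2}$$

In both cases $G$ is non-amenable. By Lemma 1 for the regular representation, the density of $g_\ell$ has exponentially small $L_2(G)$-norm. Balls grow at most exponentially, so Cauchy–Schwarz gives $\mathbb P(|g_\ell|<\varepsilon\ell)\to0$ for some $\varepsilon>0$. With (2), this gives $\rho_b(\varepsilon\ell)^p=O(\ell)$. ∎

**Proof of Theorem C.** By (F1), $p>2$. Let $X=G/K$ be the symmetric space, with base point $o$. Choose $\mu$ bi-$K$-invariant and make $b$ harmonic.

Compactly supported bi-$K$-invariant probability measures commute under convolution. Their affine averaging maps on $E$ therefore commute with that of $\mu$, so they all fix its unique fixed point $0$. It follows that $K$ fixes $0$, and that $\beta(go)=b(g)$ defines a map on $X$ with the mean value property on every sphere.

Since $X$ has rank one, $\|\beta(x)\|^p=\psi(d(o,x))$ for some function $\psi$. The function $\|\beta\|^p$ is subharmonic, so $\psi$ is non-decreasing by the maximum principle. Also $\psi(1)>0$, since otherwise $b$ would vanish on a generating set.

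For real $y,z$ we have $|y+z|^p\ge|y|^p+p|y|^{p-2}yz+c_p|z|^p$ with $c_p>0$. Apply this with $y=\beta(x)$ and $z=\beta(x')-\beta(x)$. Integrate over $\Omega$ and average over $d(x,x')=1$, as in [LP]. By monotonicity of $\psi$,
$$\psi(r+1)\ge\psi(r)+c_p\psi(1).$$
Thus $\psi(r)\gtrsim r$ for large $r$. Conversely, monotonicity and Theorem B give $\psi(r)\le\rho_b(Cr+C)^p=O(r)$. ∎

## 4. A Bochner inequality

Let $X$ be hyperbolic $n$-space over $\mathbb K$, where either $\mathbb K=\mathbb H$ and $n\ge2$, or $\mathbb K=\mathbb O$ and $n=2$. Normalise the curvature to lie in $[-4,-1]$. Put $(k,m)=(3,4n-4)$ in the first case and $(k,m)=(7,8)$ in the second, so that $Q=m+2k$. Let $p_*=p_n$ if $n\ge8$, and $p_*=Q$ otherwise.

### 4.1 Linear algebra

Endomorphisms carry the Hilbert–Schmidt inner product. A unit vector $e\in T_xX$ gives a splitting
$$T_xX=\mathbb Re\oplus I\oplus W,\qquad\dim I=k,\quad\dim W=m,$$
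into eigenspaces of $R(\cdot,e)e$, with eigenvalues $0,-4,-1$. Let $\Pi_e$ be the projection onto the $\mathbb K$-line $L=\mathbb Re\oplus I$, and let $P$ be the projection onto $I$.

As $e$ varies, the $\Pi_e$ span a parallel bundle $\mathcal A$ of symmetric endomorphisms. Under a standard identification $T_xX=\mathbb K^n$ with $e=(1,0,\dots,0)$, the fibre of $\mathcal A$ is the space of $\mathbb K$-Hermitian matrices. Thus
$$\mathcal A=\mathbb R\Pi_e\oplus\{M_\xi:\xi\in W\}\oplus\mathcal A_W.$$
Here $\mathcal A_W$ consists of endomorphisms of $W$ and contains $\mathrm{Id}_W$. The matrix $M_\xi$ is off-diagonal for $L\oplus W$, and satisfies $M_\xi e=\xi$ and $|M_\xi u|=|\xi||u|$ for $u\in L$.

Let $\mathcal P$ be the orthogonal projection from symmetric endomorphisms onto $\mathcal A$, and put
$$S=(k+1)\mathcal P-\mathrm{Id}.$$
The operator $S$ is parallel and self-adjoint. Since $\mathcal P(ee^T)=\Pi_e/(k+1)$, we have $S(ee^T)=P$. In particular,
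$$S(uu^T)u=0\quad\text{for every vector }u.\tag{3}$$

Write a symmetric endomorphism $H$ in blocks for $\mathbb Re\oplus I\oplus W$:
$$H=\begin{pmatrix}s&y^T&h^T\\ y&Z&T^T\\ h&T&N\end{pmatrix},\qquad\zeta=\operatorname{tr}Z,\quad\sigma=\operatorname{tr}N.$$
Decompose the blocks orthogonally as
$$Z=\tfrac\zeta k\mathrm{Id}+Z_0,\qquad T=-M_w|_I+T_0,\qquad N=\tfrac\sigma m\mathrm{Id}+N_1+N_2.$$
Here $w\in W$, and $T_0$ is orthogonal to every $M_\xi|_I$. Also $N_1\in\mathcal A_W$ is traceless and $N_2\perp\mathcal A_W$.

We have $\langle H,M_\xi\rangle=2\langle h-kw,\xi\rangle$ and $|M_\xi|^2=2(k+1)|\xi|^2$. Hence
$$(k+1)\mathcal PH=(s+\zeta)\Pi_e+M_{h-kw}+(k+1)\big(\tfrac\sigma m\mathrm{Id}_W+N_1\big).$$
This gives
$$\begin{aligned}
|H|^2&=s^2+2|y|^2+\tfrac{\zeta^2}k+|Z_0|^2+2|h|^2+2k|w|^2+2|T_0|^2+\tfrac{\sigma^2}m+|N_1|^2+|N_2|^2,\\
\langle S(H),H\rangle&=(s+\zeta)^2+2|h-kw|^2+(k+1)\big(\tfrac{\sigma^2}m+|N_1|^2\big)-|H|^2,\\
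\langle P,H^2\rangle&=|y|^2+\tfrac{\zeta^2}k+|Z_0|^2+k|w|^2+|T_0|^2,\\
He&=se+y+h,\qquad S(H)e=\zeta e-y-kw.
\end{aligned}\tag{4}$$

### 4.2 Three divergence identities

Let $f$ be smooth with $v=\nabla f\ne0$. Put $e=v/|v|$ and $H=\nabla^2f$, and define
$$Y_1=|v|^{p-2}\big(Hv-(\operatorname{tr}H)v\big),\qquad Y_2=|v|^{p-2}S(H)v,\qquad Y_3=|v|^{p-2}(PHv-\zeta v).$$

**Lemma 3.** We have $\operatorname{div}Y_i=|v|^{p-2}(\Phi_i+\kappa_i|v|^2)$, where
$$\begin{aligned}
\Phi_1&=|H|^2-(\operatorname{tr}H)^2+(p-2)\big(|He|^2-s\operatorname{tr}H\big),&\kappa_1&=-(m+4k),\\
\Phi_2&=\langle S(H),H\rangle+(p-2)\langle S(H)e,He\rangle,&\kappa_2&=k(m+4),\\
\Phi_3&=\langle P,H^2\rangle-3\langle S(H)e,He\rangle-\zeta\operatorname{tr}H+(p-4)(|y|^2-s\zeta),&\kappa_3&=-4k.
\end{aligned}$$

*Proof.* We use $\nabla|v|=He$ and the Ricci identity
$$(\nabla_uH)u'-(\nabla_{u'}H)u=R(u,u')v.\tag{5}$$
The formula for $Y_1$ is Bochner's, with $\mathrm{Ric}=-(m+4k)$.

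*The field $Y_2$.* The product rule gives the stated terms, with $\langle\operatorname{div}S(H),v\rangle$ in place of $\kappa_2|v|^2$. Here $\operatorname{div}S(H)=\sum_iS(\nabla_{e_i}H)e_i$ for an orthonormal basis $(e_i)$.

The totally symmetric part of $\nabla H$ is a combination of tensors $u\otimes u\otimes u$, so it contributes nothing, by (3). By (5), the remaining part is an invariant linear function of $v$. The isotropy group is transitive on unit vectors, so $\langle\operatorname{div}S(H),v\rangle=\kappa_2|v|^2$ for a constant $\kappa_2$ independent of $f$.

To find this constant, take a Busemann function. Then $|v|=1$, and $H$ is $0,2,1$ on $\mathbb Re,I,W$ respectively. So $Y_2=2ke$ has divergence $2kQ$, while (4) gives $\Phi_2=4k^2-4k+km$. Hence $\kappa_2=k(m+4)$.

*The field $Y_3$.* Put $\widetilde P=S(vv^T)=|v|^2P$. Then $Y_3=|v|^{p-4}\widetilde Y$, where $\widetilde Y=\widetilde PHv-\langle\widetilde P,H\rangle v$. We have
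$$\nabla_u\widetilde P=S\big((Hu)v^T+v(Hu)^T\big).$$
Polarising (3) gives $S(uv^T+vu^T)u=-S(uu^T)v$. Summing over an eigenbasis of $H$ yields $\operatorname{div}\widetilde P=-S(H)v$. Self-adjointness of $S$ yields $\langle\nabla_v\widetilde P,H\rangle=2\langle S(H)v,Hv\rangle$.

Let $(u_i)$ be an orthonormal basis of $I$. By (5), the third derivatives of $f$ in $\operatorname{div}\widetilde Y$ sum to
$$|v|^2\sum_i\big\langle(\nabla_{u_i}H)v-(\nabla_vH)u_i,\,u_i\big\rangle=-4k|v|^4.$$
Therefore
$$\operatorname{div}\widetilde Y=|v|^2\big(\langle P,H^2\rangle-3\langle S(H)e,He\rangle-\zeta\operatorname{tr}H\big)-4k|v|^4.$$
Finally, $\langle\nabla|v|^{p-4},\widetilde Y\rangle=(p-4)|v|^{p-2}(|y|^2-s\zeta)$. ∎

### 4.3 A positive combination

Now let $p>3$, and let $f$ be $(p-1)$-harmonic. The equation reads $\operatorname{tr}H=-(p-3)s$. Substituting this and (4) into Lemma 3 gives
$$\begin{aligned}
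\Phi_1={}&2(p-2)s^2+\tfrac{\zeta^2}k+\tfrac{\sigma^2}m+p|y|^2+|Z_0|^2+p|h|^2+2k|w|^2+2|T_0|^2+|N_1|^2+|N_2|^2,\\
\Phi_2={}&ps\zeta+\tfrac{k-1}k\zeta^2+\tfrac{k\sigma^2}m-p|y|^2-|Z_0|^2-k(p+2)\langle h,w\rangle+2k(k-1)|w|^2\\
&-2|T_0|^2+k|N_1|^2-|N_2|^2,\\
\Phi_3={}&-2s\zeta+\tfrac{\zeta^2}k+p|y|^2+|Z_0|^2+3k\langle h,w\rangle+k|w|^2+|T_0|^2.
\end{aligned}$$
We record for later use that
$$\Phi_1\ge|H|^2,\qquad\langle Y_1,\nabla|v|\rangle=|v|^{p-1}\big(|He|^2+(p-3)s^2\big)\ge0.\tag{6}$$

**Proposition 4.** For every $p<p_*$ sufficiently close to $p_*$, there are $\lambda,\theta\in\mathbb R$ and $c,C>0$ with the following property. For every $(p-1)$-harmonic function, the field $Y=Y_1+\lambda Y_2+\theta Y_3$ satisfies
$$\operatorname{div}Y\ge c|v|^{p-2}\big(|H|^2+|v|^2\big),\qquad|Y|\le C|v|^{p-1}|H|$$
on the set $\{v\ne0\}$.

*Proof.* The bound on $|Y|$ is clear. Collecting terms,
$$\begin{aligned}
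|v|^{2-p}\operatorname{div}Y={}&\kappa|v|^2+U(s,\zeta)+V(h,w)+(1+k\lambda)\big(\tfrac{\sigma^2}m+|N_1|^2\big)+(1-\lambda)|N_2|^2\\
&+(1-\lambda+\theta)\big(p|y|^2+|Z_0|^2\big)+(2-2\lambda+\theta)|T_0|^2,
\end{aligned}$$
where
$$\begin{aligned}
\kappa&=k(m+4)\lambda-4k\theta-(m+4k),\\
U&=2(p-2)s^2+(p\lambda-2\theta)s\zeta+\tfrac1k\big(1+(k-1)\lambda+\theta\big)\zeta^2,\\
V&=p|h|^2-k\big((p+2)\lambda-3\theta\big)\langle h,w\rangle+k\big(2+2(k-1)\lambda+\theta\big)|w|^2.
\end{aligned}$$
The form $U$ is positive definite exactly when
$$\mathfrak d:=8(p-2)\big(1+(k-1)\lambda+\theta\big)-k(p\lambda-2\theta)^2>0.$$

It suffices to arrange
$$\kappa=0,\qquad0<\lambda\le1,\qquad1-\lambda+\theta>0,\qquad\mathfrak d>0,\qquad V\text{ positive definite}.\tag{7}$$
Indeed, we can then replace $(\lambda,\theta)$ by $(\lambda-\varepsilon,\theta-(m+4)\varepsilon)$ with $\varepsilon>0$ small. This makes $\kappa>0$ and $\lambda<1$, and it preserves the strict conditions. Every term above is then positive definite in its variables, which proves the inequality.

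*Case 1: $\mathbb K=\mathbb H$ and $2\le n\le7$.* Take
$$\lambda=\frac{5n-2}{3(n+4)},\qquad\theta=\frac{4(n^2-2n-2)}{3(n+4)}.$$
Then $\kappa=0$ and $k\lambda>1$. We have $\lambda\le1$ because $n\le7$, and
$$1-\lambda+\theta=\frac{2(2n-3)(n-1)}{3(n+4)}>0.$$
At $p=Q$,
$$\mathfrak d=\frac{4\big(4n^3(15-n)+7n^2-108n-36\big)}{3(n+4)^2}.$$
This is positive because $4n^3(15-n)\ge128n$. So $\mathfrak d>0$ for $p$ near $Q$ as well. Finally,
$$V=Q|h-w|^2+(Q-p)\big(k\lambda\langle h,w\rangle-|h|^2\big).\tag{8}$$
The first summand vanishes only when $h=w$, and there the bracket equals $(k\lambda-1)|h|^2$. So $V$ is positive definite for small $Q-p>0$.

*Case 2: $\mathbb K=\mathbb O$.* Take $\lambda=17/105$ and $\theta=-4/5$. Then
$$\kappa=0,\qquad k\lambda=\tfrac{17}{15}>1,\qquad1-\lambda+\theta=\tfrac4{105}>0.$$
At $p=Q=22$,
$$\mathfrak d=160\cdot\tfrac{123}{105}-7\big(\tfrac{542}{105}\big)^2=\tfrac{1436}{1575}>0.$$
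Formula (8) holds again, and we conclude as in Case 1.

*Case 3: $\mathbb K=\mathbb H$ and $n\ge8$.* Take $\lambda=1$ and $\theta=\frac23(n-1)$. The first three conditions in (7) hold, and
$$V=p|h|^2-3(p-2n+4)\langle h,w\rangle+(2n+16)|w|^2.$$
This is positive definite when $9p^2-(44n-8)p+36(n-2)^2<0$. That quadratic has two distinct roots, and the larger one is $p_n$.

The inequality $p_n\le4n+2$ reduces to $(n-7)^2\ge0$. The inequality $(n-1)(n+8)\ge(n+2)^2$ gives $p_n>0.96(4n+2)$. Finally,
$$3\mathfrak d=8(p-2)(2n+7)-(3p-4n+4)^2$$
is concave in $p$. Its values at $p=2n$ and $p=4n+2$ are $28n^2+64n-128$ and $64n-100$. Both are positive, so $\mathfrak d>0$ near $p_n$. ∎

## 5. Proof of Theorem A

Since $p_G\le Q$ is known, we must show $p_G\ge p_*$. Suppose that $G$ has an unbounded action on $L_{p_0}$ with $p_0<p_*$. Choose $p>\max(p_0,3)$ as in Proposition 4, and put $q=p-1$.

Let $\Gamma<G$ be a cocompact lattice. It has property (T), and the restricted action is unbounded. By (F2), $\Gamma$ acts on some $(\Omega,\nu)$ preserving $\nu$, and there is a function $a$ with $|a|\le1$ such that
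$$b(\gamma)=a\circ\gamma^{-1}-a$$
is an unbounded cocycle in $L_p(\Omega)$. By Lemma 2, we may assume that $L_2(\Omega)$ has no non-zero invariant vector. We will show that $b$ is bounded.

### Step 1. Calculus on $(X\times\Omega)/\Gamma$

We work with measurable $\Gamma$-invariant functions and vector fields on $X\times\Omega$. All derivatives are taken in the $X$ variable. Choose $\vartheta\ge0$ in $C_c^\infty(X)$ with $\sum_\gamma\vartheta\circ\gamma=1$. For invariant $F$, write
$$\int F:=\int_{X\times\Omega}\vartheta F,$$
and define the norms $\|F\|_r$ accordingly. We need four facts.

**(i) Unfolding.** A change of variables gives $\int F\sum_\gamma\Psi\circ\gamma=\int_{X\times\Omega}F\Psi$. In particular, for $F\ge0$ and bounded $B\subset X$, we have $\int_{B\times\Omega}F\le C_B\int F$.

**(ii) Ball averages.** If $F\ge0$ and $F^\sharp(x,\omega)=\int_{B(x,1)}F(\cdot,\omega)$, then $\int F^\sharp\le C\int F$. This follows from (i).

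**(iii) Divergence theorem.** Let $\Xi$ be an invariant vector field that is locally Lipschitz in $x$. If $|\Xi|$ and $\operatorname{div}\Xi$ are integrable, then $\int\operatorname{div}\Xi=0$. Indeed, the integral equals $-\int_{X\times\Omega}\langle\nabla\vartheta,\Xi\rangle$. By (i), this is $-\int\langle\nabla\sum_\gamma\vartheta\circ\gamma,\Xi\rangle=0$.

**(iv) Poincaré inequality.** If $F$ and $\nabla F$ are square integrable, then $\|F\|_2\le C\|\nabla F\|_2$.

To prove (iv), take a ball $B\supset\operatorname{supp}\vartheta$, and let $\bar F(\omega)$ be the mean of $F(\cdot,\omega)$ on $B$. Then $\bar F(\gamma\omega)$ is the mean of $F(\cdot,\omega)$ on $\gamma^{-1}B$. Let $\gamma$ range over a finite generating set. The usual Poincaré inequality on a larger ball, together with (i), gives
$$\|F-\bar F\|_{L_2(B\times\Omega)}+\max_\gamma\|\bar F\circ\gamma-\bar F\|_{L_2(\Omega)}\le C\|\nabla F\|_2.$$
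Property (T) bounds $\|\bar F\|_{L_2(\Omega)}$ by a multiple of the second term. This proves (iv).

Now define the invariant function
$$f_0(x,\omega)=\sum_\gamma\vartheta(\gamma x)\,a(\gamma\omega).$$
We have $|f_0|\le1$ and $f_0(x,\cdot)-a=\sum_\gamma\vartheta(\gamma x)b(\gamma^{-1})$. Hence $\|\nabla f_0\|_p<\infty$, and $f_0-a\in L_p(B\times\Omega)$ for every ball $B$.

### Step 2. Dirichlet problems on sets of finite measure

Choose sets $E_j\uparrow\Omega$ of finite measure, for $j\ge1$. Define
$$D_j(x,\omega)=\inf\{d(\gamma x,o):\gamma\in\Gamma,\ \gamma\omega\in E_j\},\qquad\mathcal O_j=\{D_j<2j+2\}.$$
The function $D_j$ is invariant. For each $\omega$, it is either $1$-Lipschitz in $x$ or identically infinite. By (i), $\int1_{\mathcal O_j}\le\operatorname{vol}B(o,2j+2)\,\nu(E_j)<\infty$.

Let $\mathcal W_j$ be the reflexive Banach space of invariant functions $u$ that vanish off $\mathcal O_j$ and have $u$ and the weak gradient $\nabla u$ in $L_q$. We minimise
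$$\int1_{\mathcal O_j}|\nabla(f_0+u)|^q\qquad\text{over }u\in\mathcal W_j.$$
This energy is finite, since $q<p$ and $\mathcal O_j$ has finite measure. Truncating $f_0+u$ to $[-1,1]$ keeps $u$ in $\mathcal W_j$ and does not increase the energy. So there is a bounded minimising sequence, and hence a minimiser $u_j$ such that $f_j=f_0+u_j$ satisfies $|f_j|\le1$. Its Euler–Lagrange equation is
$$\int|\nabla f_j|^{q-2}\langle\nabla f_j,\nabla\phi\rangle=0\qquad(\phi\in\mathcal W_j).\tag{9}$$

Suppose $B\times E\subset\mathcal O_j$, where $B$ is a ball and $\nu(E)<\infty$. For $\psi\in C_c^\infty(B)$, test (9) with $\sum_\gamma(\psi\otimes1_E)\circ\gamma$ and unfold. Let $E$ vary, and let $B$ and $\psi$ run through countable dense families. This shows that, for almost every $\omega$, the function $f_j(\cdot,\omega)$ is $q$-harmonic on the open set $\{x:(x,\omega)\in\mathcal O_j\}$.

### Step 3. Bounds independent of $j$

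From now on, constants do not depend on $j$. Write $u=u_j$ and $f=f_j$. Since $u$ is bounded, we may test (9) with $\phi=|u|u$. Hölder's inequality then gives $\int|u||\nabla f|^q\le\int|u||\nabla f_0|^q$. As $p=q+1$, it follows that
$$\int|u||\nabla u|^q\le2^q\|u\|_p\|\nabla f_0\|_p^q.$$
Apply (iv) to $|u|^{p/2}$, and then use Hölder's inequality:
$$\|u\|_p^p\le C\int|u|^{p-2}|\nabla u|^2\le C\Big(\int|u||\nabla u|^q\Big)^{2/q}\Big(\int|u|^p\Big)^{1-2/q}\le C\|u\|_p^{p-2}\|\nabla f_0\|_p^2.$$
The norm $\|u\|_p$ is finite, so
$$\sup_j\|u_j\|_p<\infty.\tag{10}$$

If $D_j(x,\omega)\le2j$, then $f(\cdot,\omega)$ is $q$-harmonic on $B(x,1)$. Apply (F4), with $t$ the mean of $f_0$ on this ball. Together with the Poincaré inequality for $f_0$ on the ball, this gives
$$|\nabla f(x,\omega)|^p\le C\int_{B(x,1)}\big(|u|^p+|\nabla f_0|^p\big)(\cdot,\omega).$$
By (ii) and (10),
$$\sup_j\int1_{\{D_j\le2j\}}|\nabla f_j|^p<\infty.\tag{11}$$

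### Step 4. Integrating the Bochner inequality

Let $\eta=\min\{1,(2-D_j/j)_+\}$. Then $\eta=1$ on $\{D_j\le j\}$, and $|\nabla\eta|\le j^{-1}1_{\{D_j\le2j\}}$. Use the notation of Section 4 for $f=f_j$. Put
$$\Theta=|v|^{p-2}|H|^2\ \text{ on }\mathcal O_j\cap\{v\ne0\},\qquad\Theta=0\ \text{ elsewhere}.$$

To deal with critical points, fix a smooth non-decreasing function $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $\chi_\delta=\chi(|v|/\delta)$.

By (F4), the fields $\eta^2\chi_\delta Y_i$ are locally Lipschitz in $x$. For fixed $\delta$, both $v$ and $H$ are bounded on their supports, and these supports have finite measure. By Lemma 3, the divergences involve no third derivatives of $f$. So (iii) applies to these fields.

First apply (iii) to $\eta^2\chi_\delta Y_1$. By (6), the term containing $\nabla\chi_\delta$ is non-negative. Hence
$$\int\eta^2\chi_\delta\Theta\le C\int\eta^2|v|^p+C\int\eta|\nabla\eta|\,\chi_\delta\,\Theta^{1/2}|v|^{p/2}.$$
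Absorb the last term using Young's inequality, and let $\delta\to0$. By (11), we get $\int\eta^2\Theta<\infty$.

Next apply (iii) to $\eta^2\chi_\delta Y$. The term containing $\nabla\chi_\delta$ is bounded in absolute value by
$$C\int\eta^2\,1_{\{\delta\le|v|\le2\delta\}}\,\Theta,$$
which tends to $0$ by dominated convergence. Proposition 4 therefore gives
$$c\int\eta^2\big(\Theta+|v|^p\big)\le C\int\eta|\nabla\eta|\,\Theta^{1/2}|v|^{p/2}.$$
Young's inequality yields $\int\eta^2|v|^p\le C\int|\nabla\eta|^2|v|^p$. By (11),
$$\int1_{\{D_j\le j\}}|\nabla f_j|^p\le C/j^2.\tag{12}$$

### Step 5. Conclusion

By (10), a subsequence of $(u_j)$ converges weakly in $L_p$ to an invariant function $u_\infty$. Fix a ball $B$ and an index $i$. For large $j$ we have $B\times E_i\subset\{D_j\le j\}$. So (12) and (i) give $\nabla f_j\to0$ in $L_p(B\times E_i)$.

Hence $f_0+u_\infty$ has zero weak gradient in $x$. It therefore equals a $\Gamma$-invariant function $a'$ of $\omega$ alone. Moreover,
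$$a-a'=(a-f_0)-u_\infty\in L_p(B\times\Omega),$$
so $a-a'\in L_p(\Omega)$. Thus
$$b(\gamma)=(a-a')\circ\gamma^{-1}-(a-a')$$
is bounded. This contradiction shows that $p_G\ge p_*$. ∎
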